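\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Sn}{{\mathbb S}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{od}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\title{On the local limit of zero-field $O(N)$ ferromagnets\\ on locally tree-like graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
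We study the classical $O(N)$ ferromagnet without external field on sparse graphs which converge locally to a regular tree or to a Galton--Watson tree. For every $N\ge2$ and every temperature, we prove that the spins converge locally to the uniform mixture of the rotations of the plus state of the tree. This extends a theorem of Montanari, Mossel and Sly on the Ising model to continuous spins. The proof rests on a classification of Gibbs measures on trees by means of reflection inequalities. On regular expanders, the limit of the empirical magnetization is identified as well.
\end{abstract}

\section{Introduction}

This paper deals with the classical $O(N)$ ferromagnet in zero external field on large sparse graphs. On a finite simple graph $G=(V,E)$, the model is the probability measure
\begin{equation}\label{model}
\mu_G(ds)=\frac1{Z_G}\exp\Bigl(\beta\sum_{uv\in E}s_u\cdot s_v\Bigr)\prod_{v\in V}ds_v,\qquad s\in\Sn^V .
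\end{equation}
Throughout, $N\ge2$ and $\beta>0$ are fixed, $\Sn$ is the unit sphere of $\mathbb R^N$, and integrals over $\Sn$ refer to the uniform probability measure. The cases $N=2$ and $N=3$ are the XY and Heisenberg models. If $G$ looks like a tree around most of its vertices, as random regular graphs and sparse Erd\H os--R\'enyi graphs do, then every local limit of \eqref{model} is a Gibbs measure on that tree. At low temperature, however, a tree carries a great many Gibbs measures, and the problem is to decide which of them is selected by the finite graphs. For the Ising model this was settled by Montanari, Mossel and Sly \cite{mms} and by Basak and Dembo \cite{bd}. We solve the problem for all $N\ge2$.

Some notation is required. Let $T$ be a locally finite tree with root $o$. We write $L_R$ for the set of vertices at distance $R$ from $o$, and $T_R$ for the ball of radius $R$. For a vertex $w$, we let $D(w)$ be its set of children, $d_w:=|D(w)|$, and $T^w$ the subtree formed by $w$ and its descendants. The \emph{free state} of $T$ is the measure with marginals $\mu_{T_R}$. For $p\in\Sn$, let $\nu^p_R$ be the Gibbs distribution on $T_R$ with all spins in $L_{R+1}$ equal to $p$. By Corollary~\ref{plus} below, these measures converge to a Gibbs measure $\nu^p_T$, the \emph{plus state in direction $p$}. We put
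\[
\bar\nu_T:=\int_\Sn\nu^p_T\,dp,\qquad m(T):=\nu_T^p(s_o\cdot p),\qquad
\rho(h):=\frac{\int_\Sn (x\cdot p)\,e^{hx\cdot p}\,dx}{\int_\Sn e^{hx\cdot p}\,dx},
\]
and $\rho:=\rho(\beta)=I_{N/2}(\beta)/I_{N/2-1}(\beta)\in(0,1)$. Finite graphs $G_n=(V_n,E_n)$ \emph{converge locally} to a possibly random rooted tree $T$ if, for each $r$, the ball $B_r(o_n)$ around a uniformly chosen vertex $o_n$ converges in distribution to $T_r$, up to isomorphism. For regular graphs our result reads as follows.

\begin{theo}\label{thm:regular}
Let $d\ge3$, and let $G_n$ be $d$-regular graphs which converge locally to the $d$-regular tree $T$.
\begin{itemize}
\item[(i)] For every $r$, the total variation distance between the marginal of $\mu_{G_n}$ on $B_r(o_n)$ and the marginal of $\bar\nu_T$ on $T_r$ tends to zero in probability. Moreover, $m(T)>0$ if and only if $(d-1)\rho>1$.
\item[(ii)] Assume in addition that the spectral gaps of the $G_n$ are bounded away from zero. Let $s$ have law $\mu_{G_n}$, and let $M_n:=|V_n|^{-1}\sum_v s_v$. Then $(M_n,s|_{B_r(o_n)})$ converges in distribution to $(m(T)p,s'|_{T_r})$, where $p$ is uniform on $\Sn$ and $s'$ has conditional law $\nu^p_T$. In particular, $|M_n|\to m(T)$ in probability.
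\end{itemize}
\end{theo}

Symmetry alone does not determine the limit. Indeed, the free state is also invariant under $O(N)$ and under all automorphisms of $T$, and it differs from $\bar\nu_T$ when $(d-1)\rho>1$.

We deduce Theorem~\ref{thm:regular} from a result for random limit trees. Let $T^{(n)}$ be the tree of non-backtracking paths in $G_n$ which start at $o_n$. Using any numbering of $V_n$ to order children, we view it as a subtree of the Ulam--Harris tree. Given $o_n$, let $\mu^{(n)}$ be the law under $\mu_{G_n}$ of the configuration which assigns to each path the spin at its endpoint, and a fixed value to the vertices outside $T^{(n)}$. Thus $(T^{(n)},\mu^{(n)})$ is a random pair. We use the local topology for locally finite trees and the weak topology for measures.

\begin{theo}\label{thm:main}
Let $G_n$ be finite graphs with $|E_n|=O(|V_n|)$ which converge locally to a Galton--Watson tree. The offspring law of the root is arbitrary, and that of the other vertices has mean $b<\infty$. Then the pairs $(T^{(n)},\mu^{(n)})$ are tight, and every limit point $(T,\mu)$ in distribution satisfies
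\[
\mu=\bar\nu_T\qquad\text{almost surely.}
\]
If $b\rho\le1$, then $\bar\nu_T$ is a.s.\ the free state. If $b\rho>1$, then $m(T)>0$ a.s.\ on the event that $T$ is infinite.
\end{theo}

The assumptions hold for typical sparse Erd\H os--R\'enyi graphs and for configuration models whose degree distribution has finite variance. No expansion is assumed, and the critical temperature is included.

Theorem~\ref{thm:main} relies in turn on a classification of Gibbs measures on a fixed tree. For $e\in\Sn$, let $\sigma_e(x):=x-2(x\cdot e)e$ and $\Sn(e):=\{x\in\Sn:x\cdot e>0\}$. Given the spins, the \emph{$e$-bonds} of Wolff \cite{wolff} are obtained by opening each edge $uv$ independently with probability
\begin{equation}\label{bonds}
q_{uv}:=1-\exp\bigl(-2\beta\max\{(s_u\cdot e)(s_v\cdot e),0\}\bigr).
\end{equation}
The sign of $s_v\cdot e$ is constant on each open cluster. By Kolmogorov's zero-one law, the conditional probability that some infinite cluster has its spins in $\Sn(e)$ is $0$ or $1$. Let $A_e$ be the set of configurations $s$ for which it is $1$. This is a tail event, jointly measurable in $(s,e)$. We call a Gibbs measure $\mu$ \emph{coherent} if
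\[
\mu(A_e\cap A_{-e})=0\qquad\text{for almost every }e\in\Sn.
\]

To formulate the hypotheses on the tree, let $\lambda\in(0,1)$. Put $\theta^R_w:=1$ for $w\in L_R$ and
\begin{equation}\label{theta}
\theta_w^R:=\frac{\lambda\sum_{u\in D(w)}\theta_u^R}{1+\lambda\sum_{u\in D(w)}\theta_u^R}\qquad\text{for }w\in T_{R-1}.
\end{equation}
These numbers decrease to a limit $\theta_w$ as $R\to\infty$. By the series and parallel laws, $\theta_w>0$ if and only if $T^w$ is transient when its edges of depth $j$ have conductance $\lambda^j$. We call a vertex $u$ \emph{$k$-rich} if some vertex of $T^u$ within distance $k$ of $u$ has two children with $\theta\ge1/k$. We call $w$ \emph{$k$-good} if $d_w\le k$ and $w$ has a $k$-rich child. We consider two alternative conditions.
\begin{itemize}
\item[(T1)] $\liminf_{R\to\infty}\rho^R|L_R|<\infty$.
\item[(T2)] $T$ is infinite, and there are $\lambda\in(0,\rho)$ and $k\in\mathbb N$ such that every ray of $T$ contains infinitely many $k$-good vertices.
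\end{itemize}
As shown in the appendix, the trees in Theorem~\ref{thm:main} satisfy one of them almost surely.

\begin{theo}\label{thm:tree}
Let $T$ satisfy (T1) or (T2), and let $\nu$ be an extremal Gibbs measure on $T$ which is coherent. Then $\nu=\nu_T^p$ for some $p\in\Sn$. Under (T1), $\nu$ is the free state, and under (T2) we have $m(T)>0$.
\end{theo}

To our knowledge, the zero-field local limit in the ordered phase has so far been identified only for discrete spins. In a nonzero field, the Ising model was treated by Dembo and Montanari \cite{dm}. The zero-field results of \cite{mms,bd} were followed by results for Potts and random-cluster models, see \cite{bds,rc}. For the XY model on random graphs there are predictions based on the cavity method \cite{lrt}. On the tree itself, Pemantle and Steif \cite{ps} identified $b\rho=1$ as the threshold for a robust phase transition. Very recently, the Lee--Yang theorem was extended to all $N$ in \cite{ly1,ly2}, see also \cite{kozitsky}. This controls the model in a fixed nonzero field, but it does not allow one to remove the field before the graph becomes infinite. In \cite{mms}, that difficulty is resolved by showing that mixtures of the plus and minus states are the only Gibbs measures with maximal edge correlation. We do not know such a statement for $N\ge3$, where the second Griffiths inequality for the products $s_u\cdot s_v$ is not available (cf.\ \cite[Remark 4]{gm}).

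We work instead with reflections of the sphere of spins. An extremal Gibbs measure on a tree is described by a family of densities on $\Sn$, one for each vertex. Coherence implies that, for each hyperplane through the origin, all these densities satisfy the same reflection inequality. Hence they are foliated Schwarz symmetric about a common axis. Reflection criteria for this type of symmetry are due to Brock \cite{brock} and, for families of functions, to Salda\~na and Weth \cite{sw}. Pairs of orthogonal reflections, which were used for the Villain model in \cite{df}, yield a second monotonicity property. Together with a Hopf type estimate, this places the measure between the plus state and a state with a weak boundary field. The comparison uses an FKG property found for $N=2,3$ in \cite{chayes,cc}, which holds on trees for all $N$. The two bounds are then shown to agree by analytic continuation, in the spirit of \cite{lml}. Finally, coherence of local limits follows from the argument of Aizenman, Kesten and Newman \cite{akn,ggr}, which Hutchcroft \cite{hutchcroft} adapted to the Ising model.

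Section~\ref{sec:prelim} contains the description of extremal measures, the comparison inequality and a Lee--Yang lemma. In Section~\ref{sec:refl} we derive the reflection inequalities and the estimates which follow from them. Theorem~\ref{thm:tree} is proved in Section~\ref{sec:tree} and Theorem~\ref{thm:main} in Section~\ref{sec:graphs}. In Section~\ref{sec:regular} we prove Theorem~\ref{thm:regular} and comment on the scope of the method.

\section{Preliminaries}\label{sec:prelim}

Let $K(x,y):=e^{\beta x\cdot y}/Z_\beta$ with $Z_\beta:=\int_\Sn e^{\beta x\cdot y}dy$. We also write $K$ for the associated integral operator. Then $e^{-2\beta}\le K(x,y)\le e^{2\beta}$, $K1=1$, and $K$ multiplies linear functions by $\rho$. By the Funk--Hecke formula, all eigenvalues of $K$ are positive.

We use the following standard facts, see \cite[Chapter 7]{georgii}. Every Gibbs measure is a mixture of extremal ones. An extremal Gibbs measure $\nu$ is trivial on tail events, and for $\nu$-a.e.\ $\xi$ it is the weak limit of the Gibbs distributions on $T_R$ with boundary condition $\xi$.

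\begin{lemma}\label{messages}
Let $\nu$ be an extremal Gibbs measure on $T$. Then there are positive continuous probability densities $f_w$ on $\Sn$ such that, with $F_w:=Kf_w$,
\begin{equation}\label{recursion}
f_w\ \propto\prod_{u\in D(w)}F_u\qquad\text{for all }w\in T,
\end{equation}
and such that the marginal of $\nu$ on any finite subtree $\Lambda\ni o$ is proportional to
\begin{equation}\label{marginal}
\prod_{w\in\Lambda}\ \prod_{u\in D(w)\setminus\Lambda}F_u(s_w)\ \mu_\Lambda(ds).
\end{equation}
\end{lemma}

\begin{proof}
For the distribution on $T_R$ with boundary condition $\xi$, put $F_u:=K(\cdot,\xi_u)$ for $u\in L_{R+1}$, and integrate out the spins level by level. This gives \eqref{recursion} and \eqref{marginal} inside $T_R$. The functions $F_u$ are uniformly Lipschitz with values in $[e^{-2\beta},e^{2\beta}]$, so we may let $R\to\infty$ along a diagonal subsequence.
\end{proof}

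Formula \eqref{marginal} with root $w$ defines a Gibbs measure $\nu_w$ on $T^w$, under which $s_w$ has density $f_w$. Given $s_w=x$, the configurations on the trees $T^u$, $u\in D(w)$, are independent with laws
\begin{equation}\label{markov}
F_u(x)^{-1}K(x,s_u)\,\nu_u(ds).
\end{equation}
In particular, $\nu_w$ is equivalent to the marginal of $\nu$ on $T^w$.

Next we fix $p\in\Sn$ and write $t_v:=s_v\cdot p=\tau_va_v$ with $\tau_v\in\{\pm1\}$ and $a_v\in[0,1]$. A function $g$ on $[-1,1]$ is identified with $x\mapsto g(x\cdot p)$, and $K$ preserves functions of this form. We denote the even and odd parts of $g$ by $g_\ev$ and $g_\od$, and we put
\[
\cC:=\{g\in C[-1,1]:\ g_\ev,\,g_\od\text{ are nonnegative and nondecreasing on }[0,1]\}.
\]
This cone is closed under products and contains $t$ and $e^{ht}$ for $h\ge0$. Let $\cK$ be the set of finite products $\prod_vg_v(t_v)$ with $g_v\in\cC$.

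\begin{lemma}\label{griffiths}
Let $\Lambda$ be a finite tree, let $g_v$, $v\in\Lambda$, be positive continuous nondecreasing functions on $[-1,1]$, and let $\langle\cdot\rangle$ be the expectation for the measure proportional to $\prod_vg_v(t_v)\,\mu_\Lambda(ds)$. Then
\[
\langle XY\rangle\ge\langle X\rangle\langle Y\rangle\qquad\text{for all }X,Y\in\cK.
\]
Moreover, $\langle X\rangle$ does not decrease if the spins in a set $U\subset\Lambda$ are pinned to the value $p$.
\end{lemma}

\begin{proof}
By approximation we may take the $g_v$ smooth. Write $s_v=\tau_va_vp+(1-a_v^2)^{1/2}\xi_v$ with a unit vector $\xi_v\perp p$. Under the uniform measure, $\tau_v$, $a_v$ and $\xi_v$ are independent. Since $\Lambda$ is a tree, integration over the $\xi_v$ produces the factor
\[
W(a):=\prod_{uv}\Omega\bigl(\beta^2(1-a_u^2)(1-a_v^2)\bigr),
\]
where $\Omega(r^2)$ is the mean of $e^{r\xi\cdot\xi'}$ over unit vectors $\xi,\xi'\perp p$. The entire function $\Omega$ has nonnegative Taylor coefficients, so $r\mapsto\log\Omega(e^r)$ is convex. As $\log(1-a^2)$ is decreasing, it follows that $\partial_{a_u}\partial_{a_v}\log W\ge0$ for $u\ne v$.

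Given $a$, the signs $\tau$ form an Ising model with couplings $\beta a_ua_v$ and fields $\frac12\log(g_v(a_v)/g_v(-a_v))$. These parameters are nonnegative and nondecreasing in $a$, with nonnegative mixed derivatives. By the Griffiths inequalities for the Ising model, the products $\tau_A=\prod_{v\in A}\tau_v$ have nonnegative expectations and covariances. Hence the Ising partition function $Z(a)$ satisfies $\partial_{a_u}\partial_{a_v}\log Z\ge0$ for $u\neq v$. The law of $a$ has density proportional to $WZ$ with respect to a product measure, so it satisfies the FKG inequality \cite{kr}.

Now $X$ and $Y$ are sums of terms $\varphi_A(a)\tau_A$ with $\varphi_A$ nonnegative and nondecreasing. By the Griffiths inequalities again, $\langle X|a\rangle$ and $\langle Y|a\rangle$ are nondecreasing in $a$, and $\langle XY|a\rangle\ge\langle X|a\rangle\langle Y|a\rangle$. The FKG inequality gives the first claim. For the second, take $Y=\prod_{v\in U}e^{ht_v}$ and let $h\to\infty$.
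\end{proof}

By a \emph{field} $h$ at $v$ we mean a weight $e^{ht_v}$, and by an \emph{exponential} we mean a function $\exp\sum_v c_vt_v$ with finitely many $c_v\ge0$.

\begin{remark}\label{determine}
Consider probability measures on $\Sn^{T_r}$ whose density with respect to $\mu_{T_r}$ depends only on $t=(t_v)$. They all have the same conditional law given $t$, and this law is weakly continuous in $t$. By the Stone--Weierstrass theorem, equality and weak convergence of such measures can therefore be tested on exponentials.
\end{remark}

\begin{coro}\label{plus}
The limit $\nu^p_T=\lim_R\nu^p_R$ exists and does not depend on the choice of the root. Moreover, $\nu_R^p(X)\downarrow\nu^p_T(X)$ for $X\in\cK$.
\end{coro}

\begin{proof}
The measure $\nu^p_R$ is $\mu_{T_R}$ with fields $\beta d_w$ at $w\in L_R$. Pinning $L_R$ turns it into $\nu^p_{R-1}$, so Lemma~\ref{griffiths} and Remark~\ref{determine} give monotonicity and convergence. Nested balls with different centers are compared by pinning in the same way.
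\end{proof}

The last tool is a Lee--Yang lemma. The absence of zeros is a special case of the theorems in \cite{ly1,ly2}. On trees there is a short proof by the method of Lieb and Sokal \cite{ls}, which also gives the sign information that we need. Let $\HH:=\{z\in\mathbb C:\Re z>0\}$.

\begin{lemma}\label{leeyang}
On a finite tree, consider complex fields $h_v$ with $\Re h_v\ge0$, at least one of which lies in $\HH$. Then the partition function is nonzero, and $\Re\langle t_v\rangle\ge0$ for every $v$. Moreover, $|\langle X\rangle|\ge1$ for every exponential $X$.
\end{lemma}

\begin{proof}
For $j=1,2$, let $\cH_j$ be the closure, under locally uniform convergence in $\mathbb C^j$, of the polynomials without zeros in $\HH^j$. These classes are closed under products. By Hurwitz's theorem, a nonzero element of $\cH_1$ has no zeros in $\HH$. For $\Re h\ge0$ we have $e^{ht}=\lim(1+ht/n)^n\in\cH_1$.

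If a polynomial $Q$ has no zeros in $\HH^j$ and $z$ is one of its variables, then factorization in $z$ gives $\Re(\partial_zQ/Q)\ge0$ in $\HH^j$. Hence $\partial_z+\alpha$ preserves $\cH_j$ for $\Re\alpha>0$, and by continuity for $\Re\alpha\ge0$. So does $g(\partial_z)$, for every polynomial $g$ without zeros in $\HH$.

Let $j_1,j_2,\dots$ be the positive zeros of the Bessel function $J_{N/2-1}$. For $x\cdot p=t$, the product formula for this function gives
\[
\Phi(t,z):=\int_\Sn e^{(\beta x+zp)\cdot y}\,dy=\prod_{l\ge1}\Bigl(1+\frac{\beta^2+z^2+2\beta zt}{j_l^2}\Bigr).
\]
The $l$-th factor equals $j_l^{-2}z\,\bigl(z+(j_l^2+\beta^2)/z+2\beta t\bigr)$, which does not vanish in $\HH^2$. Thus $\Phi\in\cH_2$. For a polynomial $g$ as above it follows that
\[
Z_\beta\,Kg=\lim_{z\downarrow0}g(\partial_z)\Phi(\cdot,z)\in\cH_1.
\]
On functions of $t'=y\cdot p$, the operator $Z_\beta K$ has the kernel $e^{\beta tt'}\Omega(\beta^2(1-t^2)(1-t'^2))$, which is entire in $t$. We may therefore pass to limits in $g$. Since $K$ is injective, it preserves $\cH_1\setminus\{0\}$. Using $\prod_l(1+z^2/j_l^2)$ in place of $\Phi$, we see in the same way that $z\mapsto\int_\Sn g(y\cdot p)e^{zy\cdot p}dy$ belongs to $\cH_1\setminus\{0\}$ whenever $g$ does.

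Now root the tree at a vertex whose field lies in $\HH$, and integrate out the spins starting from the leaves. By the above, the partition function is nonzero. It remains nonzero if a factor $t_v+\alpha$ with $\alpha\in\HH$ is inserted. Hence $\langle t_v\rangle\ne-\alpha$ for all $\alpha\in\HH$, that is, $\Re\langle t_v\rangle\ge0$. Since $\Re\langle t_v\rangle$ is the derivative of the logarithm of the modulus of the partition function with respect to $\Re h_v$, the last claim follows.
\end{proof}

\section{Reflection inequalities and related estimates}\label{sec:refl}

We begin with the invariance underlying Wolff's construction.

\begin{lemma}\label{flip}
Let $s$ be distributed according to a Gibbs measure on a locally finite graph, let $e_1,e_2$ be orthonormal, and let the $e_1$-bonds and $e_2$-bonds be independent given $s$. Fix a vertex. If its $e_1$-cluster is finite, apply $\sigma_{e_1}$ to all spins of this cluster, and keep all bonds. This map preserves the joint law of spins and bonds.
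\end{lemma}

\begin{proof}
Restrict to the event that the cluster has a given finite vertex set $\Lambda$, and condition on the spins outside $\Lambda$. The weight of an edge inside $\Lambda$ is unchanged when both spins are reflected. An edge $uv$ leaving $\Lambda$ is closed, and its weight is
\[
e^{\beta s_u\cdot s_v}(1-q_{uv})=\exp\bigl(\beta s_u^\perp\cdot s_v^\perp-\beta|s_u\cdot e_1|\,|s_v\cdot e_1|\bigr),
\]
where $\perp$ denotes the projection orthogonal to $e_1$. This is unchanged as well. The law of the $e_2$-bonds depends only on the numbers $s_v\cdot e_2$, which are not affected.
\end{proof}

For the rest of this section, $\nu$ is a coherent extremal Gibbs measure on $T$, and $f_w,F_w,\nu_w$ are as in Section~\ref{sec:prelim}.

\begin{prop}\label{axis}
There is $p\in\Sn$ such that every $f_w$ is a nondecreasing function of $x\cdot p$ and belongs to $\cC$. Moreover, $\nu(A_{-e})=0$ for some $e\in\Sn$ with $e\cdot p\ge\frac12$.
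\end{prop}

\begin{proof}
Consider the sets
\begin{align*}
\cN&:=\{e\in\Sn:\ \nu(A_{-e})=0\},\\
\cM&:=\{e\in\Sn:\ f_w\ge f_w\circ\sigma_e\text{ in }\Sn(e)\text{ for all }w\in T\}.
\end{align*}
By coherence and tail triviality, $\cN\cup-\cN$ has full measure. Let $e\in\cN$. Then, also under $\nu_w$, all infinite $e$-clusters have their spins in $\Sn(e)$. If $\varphi$ is bounded, odd under $\sigma_e$ and nonnegative in $\Sn(e)$, Lemma~\ref{flip} yields
\begin{equation}\label{odd}
\int_\Sn\varphi f_w=\E_{\nu_w}\bigl[\varphi(s_w);\ \text{the $e$-cluster of $w$ is infinite}\bigr]\ge0.
\end{equation}
Hence $\cN\subset\cM$. Since $\cM$ is closed, $\cM\cup-\cM=\Sn$.

If all $f_w$ are constant, the claim holds with any $p=e\in\cN$. Otherwise, let $f=f_{w_0}$ be nonconstant and put $\bar x:=\int_\Sn xf(x)\,dx$. For $e\in\cM$ we have
\[
\bar x\cdot e=\int_{\Sn(e)}(x\cdot e)\,(f-f\circ\sigma_e)\,dx\ge0,
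\]
with equality only if $f=f\circ\sigma_e$. If $\bar x$ were zero, $f$ would be invariant under all reflections and thus constant. So we may define $p:=\bar x/|\bar x|$. If $e\cdot p>0$, then $-e\notin\cM$. Consequently $\Sn(p)\subset\cM$, and almost every $e\in\Sn(p)$ lies in $\cN$. For $x\cdot p>x'\cdot p$, the choice $e=(x-x')/|x-x'|$ gives $f_w(x)\ge f_w(x')$. By continuity, each $f_w$ is a nondecreasing function of $x\cdot p$.

It remains to consider the even parts. Let $e_1,e_2\in\cN$ be orthonormal, and put
\[
\Delta f:=f-f\circ\sigma_{e_1}-f\circ\sigma_{e_2}+f\circ\sigma_{e_1}\circ\sigma_{e_2}.
\]
Let $\varphi$ be odd under both reflections and nonnegative in $\Sn(e_1)\cap\Sn(e_2)$. By two applications of Lemma~\ref{flip}, only the event that both clusters of $w$ are infinite contributes to $\E_{\nu_w}\varphi(s_w)$. This expectation is therefore nonnegative, so that
\begin{equation}\label{double}
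\Delta f_w\ge0\qquad\text{in }\Sn(e_1)\cap\Sn(e_2).
\end{equation}
By density, \eqref{double} holds for all orthonormal $e_1,e_2\in\Sn(p)$. Given $0\le\phi<\phi'\le\pi/2$, put $\alpha:=(\phi'-\phi)/2$ and $\gamma:=(\phi'+\phi)/2$, and choose $e_1,e_2,x$ such that
\begin{equation}\label{frame}
p=\cos\alpha\,e_1+\sin\alpha\,e_2,\qquad x=\cos\gamma\,e_1+\sin\gamma\,e_2 .
\end{equation}
Then $0\le\Delta f_w(x)=2(f_w)_\ev(\cos\phi)-2(f_w)_\ev(\cos\phi')$, and thus $f_w\in\cC$.
\end{proof}

From now on $p$ is the vector given by Proposition~\ref{axis}. For a positive function $f$ of $t=x\cdot p$ we put
\[
m(f):=\frac{\int_\Sn tf}{\int_\Sn f},\qquad\kappa(f):=\frac{\int_\Sn(Nt^2-1)f}{(N-1)\int_\Sn f}.
\]
The next lemma says that $K$ makes reflection inequalities quantitatively strict. Its first part is a counterpart, for the operator $K$, of the Harnack--Hopf estimate in \cite[Lemma 3.1]{sw}.

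\begin{lemma}\label{hopf}
There are $c,C>0$, depending only on $\beta$ and $N$, with the following properties. Let $f$ be a positive continuous probability density which is a nondecreasing function of $t$, and let $F:=Kf$. Then $F$ is Lipschitz in $t$, and
\begin{equation}\label{hopf1}
c\,m(f)\le F',\ (\log F)'\le C\,m(f)\qquad\text{a.e.\ in }[-1,1].
\end{equation}
If moreover $f\in\cC$, then $\kappa(f)\ge0$ and
\begin{equation}\label{hopf2}
e^{-\eps t}F\in\cC\qquad\text{for }0\le\eps\le c\min\{m(f),\kappa(f)\}.
\end{equation}
\end{lemma}

\begin{proof}
For $x,y\in\Sn(e)$, put $K_e(x,y):=K(x,y)-K(\sigma_ex,y)$. By the mean value theorem,
\begin{equation}\label{Ke}
2\beta e^{-2\beta}(x\cdot e)(y\cdot e)\le K_e(x,y)\le2\beta e^{2\beta}(x\cdot e)(y\cdot e).
\end{equation}
For $e\in\Sn(p)$ we have $f\ge f\circ\sigma_e$ in $\Sn(e)$, and
\begin{gather*}
F(x)-F(\sigma_ex)=\int_{\Sn(e)}K_e(x,y)\,(f-f\circ\sigma_e)(y)\,dy,\\
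\int_{\Sn(e)}(y\cdot e)\,(f-f\circ\sigma_e)(y)\,dy=m(f)\,p\cdot e.
\end{gather*}
Since $x\cdot p-\sigma_ex\cdot p=2(x\cdot e)(p\cdot e)$ and $e^{-2\beta}\le F\le e^{2\beta}$, this gives \eqref{hopf1}.

Now let $f\in\cC$. Choose $e_1,e_2,x$ as in \eqref{frame}, and write $x_i,y_i$ for the corresponding coordinates. In $Q:=\Sn(e_1)\cap\Sn(e_2)$ we have
\[
\Delta f(y)=2f_\ev(y_1\cos\alpha+y_2\sin\alpha)-2f_\ev(y_1\cos\alpha-y_2\sin\alpha)\ge0.
\]
Moreover, $\int_Qy_1y_2\,\Delta f=\int_\Sn y_1y_2f=\kappa(f)\cos\alpha\sin\alpha$. Hence $\kappa(f)\ge0$, and
\[
\Delta F(x)=\frac4{Z_\beta}\int_Q\sinh(\beta x_1y_1)\sinh(\beta x_2y_2)\,\Delta f(y)\,dy\ge\frac{\beta^2}{Z_\beta}\,\kappa(f)\sin2\gamma\,\sin2\alpha .
\]
As $\sin2\gamma\sin2\alpha=\cos^2\phi-\cos^2\phi'$, we obtain $F_\ev'(a)\ge\beta^2Z_\beta^{-1}\kappa(f)\,a$ for a.e.\ $a\in[0,1]$. By \eqref{hopf1}, also $c\,m(f)\le F_\od'\le C$ and $F_\ev'\le C$. The derivatives of the even and odd parts of $e^{-\eps t}F$, divided by $\cosh\eps a$, are therefore
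\begin{align*}
F_\ev'-\eps F_\od+(\eps F_\ev-F_\od')\tanh\eps a&\ \ge\ \bigl(\beta^2Z_\beta^{-1}\kappa(f)-2C\eps\bigr)a,\\
F_\od'-\eps F_\ev+(\eps F_\od-F_\ev')\tanh\eps a&\ \ge\ c\,m(f)-(e^{2\beta}+C)\eps .
\end{align*}
This yields \eqref{hopf2} after decreasing $c$.
\end{proof}

So far we have not excluded that the $f_w$ are constant, or nearly so. This is done by a second use of coherence.

\begin{lemma}\label{lower}
For every $\lambda\in(0,\rho)$ there is $\delta=\delta(\lambda,\beta,N)>0$ such that $m(f_w)\ge\delta\,\theta_w$ for all $w\in T$.
\end{lemma}

\begin{proof}
Let $e$ be as in Proposition~\ref{axis}. For $w\in T_R$, let $\pi_w(x)$ be the probability under $\nu_w$, given $s_w=x$, that $w$ is joined to $L_R$ by open $e$-bonds. Put
\[
\chi^R_w:=\int_{\Sn(e)}(x\cdot e)\,\pi_w(x)f_w(x)\,dx.
\]
Since all infinite clusters have their spins in $\Sn(e)$, formula \eqref{odd} with $\varphi(x)=x\cdot e$ shows that
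\begin{equation}\label{chi}
\chi_w^R\downarrow m(f_w)\,p\cdot e\qquad\text{as }R\to\infty .
\end{equation}
It thus suffices to prove $\chi_w^R\ge\delta\theta_w^R$, which we do by induction from $L_R$ towards the root. Define $\eta>0$ by $e^{-4C\eta}\rho=\lambda$, and put $M:=\sum_{u\in D(w)}m(f_u)$. By \eqref{recursion} and \eqref{hopf1}, we have $cM\le(\log f_w)'\le CM$.

\emph{Case 1: $M\ge\eta$.} Then $e^{-c\eta t}f_w$ is nondecreasing, so $m(f_w)\ge\rho(c\eta)$. By \eqref{chi}, we get $\chi_w^R\ge\rho(c\eta)/2\ge\delta$ if $\delta$ is small.

\emph{Case 2: $M<\eta$.} Since $f_w$ and the $F_u$ have mean one, we have $f_w\ge e^{-2C\eta}$ and $F_u\le e^{2C\eta}$ for $u\in D(w)$. If $w\in L_R$, then $\pi_w=1$, and $\chi_w^R\ge\delta$ for small $\delta$. Otherwise, \eqref{bonds} and \eqref{markov} give, in $\Sn(e)$,
\[
\pi_w=1-\prod_{u\in D(w)}(1-r_u)\ge\frac{\sum_ur_u}{1+\sum_ur_u},\qquad
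r_u(x):=\frac1{F_u(x)}\int_{\Sn(e)}K_e(x,y)\,\pi_u(y)f_u(y)\,dy.
\]
By \eqref{Ke}, $r_u\le C_1\chi_u^R$ with $C_1:=2\beta e^{4\beta}$. Furthermore, $\int_{\Sn(e)}(x\cdot e)K_e(x,y)\,dx=\rho\,y\cdot e$ and $f_w/F_u\ge e^{-4C\eta}$. Consequently,
\[
\chi_w^R\ge\frac{\lambda\sum_u\chi_u^R}{1+C_1\sum_u\chi_u^R}\ge\frac{\delta\lambda\sum_u\theta_u^R}{1+C_1\delta\sum_u\theta_u^R}\ge\delta\,\theta_w^R,
\]
provided that $C_1\delta\le\lambda$. The three restrictions on $\delta$ involve only $\lambda$, $\beta$ and $N$.
\end{proof}

\begin{coro}\label{good}
For $\lambda\in(0,\rho)$ and $k\in\mathbb N$, there is $\eps>0$ such that $e^{-\eps t}f_w\in\cC$ for every $k$-good vertex $w$.
\end{coro}

\begin{proof}
All constants below depend only on $k,\lambda,\beta,N$. By Lemma~\ref{hopf}, every $F_u$ is nondecreasing and lies in $\cC$. Suppose that $v$ has two children with $\theta\ge1/k$, and let $F,\tilde F$ be their functions $F_u$. By Lemma~\ref{lower} and \eqref{hopf1}, we have $F',\tilde F'\ge c_1>0$. This bounds $m(F\tilde F)$ from below. It also shows that
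\[
(F\tilde F)_\ev(a)-c_1^2a^2=F_\ev\tilde F_\ev+\bigl(F_\od\tilde F_\od-c_1^2a^2\bigr)
\]
is nondecreasing on $[0,1]$. Hence the covariance of $t^2$ and $F\tilde F$ under the uniform measure is at least $c_1^2\operatorname{Var}(t^2)$, which bounds $\kappa(F\tilde F)$ from below. Since $f_v$ is $F\tilde F$ times an element of $\cC$, Lemma~\ref{griffiths} for a single vertex gives the same positive lower bounds for $m(f_v)$ and $\kappa(f_v)$.

By \eqref{hopf2} and \eqref{recursion}, the parent $v'$ of $v$ then satisfies $e^{-\eps_1t}f_{v'}\in\cC$ for some $\eps_1>0$. Lemma~\ref{griffiths} gives $m(f_{v'})\ge m(e^{\eps_1t})>0$ and $\kappa(f_{v'})\ge\kappa(e^{\eps_1t})>0$, so this step can be repeated. Every $k$-good vertex is reached from some such $v$ in at least one and at most $k+1$ steps. We take $\eps:=\min\{\eps_1,\dots,\eps_{k+1}\}$.
\end{proof}

\section{Coherent Gibbs measures on trees}\label{sec:tree}

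We now prove Theorem~\ref{thm:tree}, keeping the notation of Section~\ref{sec:refl}. The marginal of $\nu$ on $T_{R+1}$ is $\mu_{T_{R+1}}$ with the nondecreasing weights $f_w$, $w\in L_{R+1}$. Pinning $L_{R+1}$ and letting $R\to\infty$, we get
\begin{equation}\label{upper}
\nu(X)\le\nu^p_T(X)\qquad\text{for all }X\in\cK .
\end{equation}
In the same way, $m(f_w)\le m(T^w)$ for all $w$.

\begin{proof}[Proof of Theorem~\ref{thm:tree} under (T1)]
We first show that $m(T)=0$. This is clear for finite $T$, so let $T$ be infinite. For $z\in\HH$, let $m_R(z)$ be the expectation of $t_o$ on $T_R$ with fields $zd_w$ at $w\in L_R$. By Lemma~\ref{leeyang}, $m_R$ is holomorphic with $\Re m_R\ge0$. For real $z\ge\beta$, Lemma~\ref{griffiths} gives
\[
\nu_R^p(t_o)\le m_R(z)\le\nu^p_{R-1}(t_o).
\]
Vitali's theorem, applied to the bounded functions $1/(1+m_R)$, shows that $m_R(z)\to m(T)$ for all $z\in\HH$. On the other hand, by Harnack's inequality in the half-plane, $m_R(z)/z$ is nonincreasing for real $z>0$. Since $m_R(0)=0$ and $\mu_{T_R}(t_ot_w)=\rho^R/N$ for $w\in L_R$, we find
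\[
m_R(z)\le z\,m_R'(0)=\frac zN\,\rho^R|L_{R+1}|\qquad\text{for }z>0.
\]
Using (T1), we let $R\to\infty$ along a subsequence and then $z\to0$. This gives $m(T)=0$.

Every subtree $T^w$ also satisfies (T1). Hence $m(f_w)=0$, and $F_w\equiv1$ by \eqref{hopf1}. By \eqref{marginal}, $\nu$ is the free state. The measure $\nu_R^p$ is described by \eqref{marginal} as well, with nondecreasing densities whose first moments tend to $m(T^w)=0$. So \eqref{hopf1} shows that $\nu^p_T$ is the free state too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree} under (T2)]
For $R\in\mathbb N$, let $\Pi_R$ be the set of $k$-good vertices outside $T_R$ which have no other $k$-good ancestor outside $T_R$. Let $\Lambda_R$ arise from $T$ by deleting all proper descendants of $\Pi_R$. By (T2) and K\"onig's lemma, $\Lambda_R$ is finite and $\Pi_R\neq\emptyset$. Also, $T_{R+1}\subset\Lambda_R$. Let $\langle\cdot\rangle_{R,z}$ be the expectation on $\Lambda_R$ with field $z$ at each vertex of $\Pi_R$. We fix an exponential $X$ and take $R$ so large that $X$ depends only on $T_R$.

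We claim that
\begin{equation}\label{sandwich}
\nu_T^p(X)\le\langle X\rangle_{R,z}\le\nu^p_R(X)\qquad\text{for real }z\ge\beta k.
\end{equation}
The upper bound follows by pinning $L_{R+1}$. For the lower bound, start from $\nu^p_{R'}$ with $R'$ large and pin the children of $\Pi_R$. This produces $\mu_{\Lambda_R}$ with fields $\beta d_w\le z$ at $w\in\Pi_R$, which we then raise to $z$. By Lemma~\ref{griffiths}, neither operation decreases the expectation of $X$, and \eqref{sandwich} follows.

By Lemma~\ref{leeyang}, the functions $z\mapsto1/\langle X\rangle_{R,z}$ are holomorphic and bounded by one in $\HH$. Hence \eqref{sandwich} and Vitali's theorem imply
\begin{equation}\label{weakfield}
\lim_{R\to\infty}\langle X\rangle_{R,z}=\nu_T^p(X)\qquad\text{for every }z\in\HH.
\end{equation}
Now let $\eps$ be given by Corollary~\ref{good}, and note that it does not depend on $R$. The function $Y:=\prod_{w\in\Pi_R}e^{-\eps t_w}f_w(t_w)$ belongs to $\cK$. By \eqref{recursion}, \eqref{marginal} and Lemma~\ref{griffiths},
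\[
\nu(X)=\frac{\langle XY\rangle_{R,\eps}}{\langle Y\rangle_{R,\eps}}\ge\langle X\rangle_{R,\eps}.
\]
Together with \eqref{weakfield} and \eqref{upper}, this gives $\nu(X)=\nu^p_T(X)$. By Remark~\ref{determine}, $\nu=\nu^p_T$. Finally, $T$ has a $k$-good vertex, so $\theta_o>0$ by \eqref{theta}, and $m(T)=m(f_o)>0$ by Lemma~\ref{lower}.
\end{proof}

\section{Proof of the main result for finite graphs}\label{sec:graphs}

To apply Theorem~\ref{thm:tree}, we must show that local limits are coherent. Fix $e\in\Sn$. The \emph{size} $|C|$ of an $e$-cluster $C$ is the number of edges with at least one endpoint in $C$. We say that an edge $uv$ is an \emph{$(\ell,\delta)$-interface} if $(s_u\cdot e)(s_v\cdot e)<-\delta$ and the clusters of $u$ and $v$ both have size at least $\ell$.

\begin{lemma}\label{interface}
For each $\delta>0$ there are numbers $\eta_\ell\to0$ such that, on every finite graph $G=(V,E)$, the expected number of $(\ell,\delta)$-interfaces under $\mu_G$ is at most $\eta_\ell|E|$.
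\end{lemma}

\begin{proof}
We first condition on $s$, so that the indicators $\omega_{uv}$ of the open edges are independent with means $q_{uv}$. For a cluster $C$, let $h(C)$ be the sum of $q_{uv}-\omega_{uv}$ over the edges which meet $C$. Reveal the edges meeting the cluster $C_v$ of a vertex $v$ one at a time. The partial sums form a martingale with increments bounded by one, which stops after $|C_v|$ steps at the value $h(C_v)$. By Azuma's inequality,
\[
\PP\bigl(|C_v|\ge\ell,\ h(C_v)>|C_v|^{3/4}\bigr)\le\sum_{j\ge\ell}e^{-\sqrt j/2}.
\]
Since $h(C)\le|C|\le\sum_{v\in C}\deg v$, it follows that
\begin{equation}\label{azuma}
\E\sum_{|C|\ge\ell}h(C)\le2\alpha_\ell|E|,\qquad\alpha_\ell:=\ell^{-1/4}+\sum_{j\ge\ell}e^{-\sqrt j/2}.
\end{equation}

Let $n_{uv}\in\{0,1,2\}$ be the number of clusters of size at least $\ell$ which meet $uv$. The left side of \eqref{azuma} equals
\[
\sum_{uv}\E\bigl[(q_{uv}-\omega_{uv})n_{uv}\bigr]=\sum_{uv}q_{uv}\,\E\bigl[n_{uv}-n_{uv}^+;\ \omega_{uv}=0\bigr],
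\]
where $n^+_{uv}$ is the value of $n_{uv}$ after $uv$ has been opened. The difference $n_{uv}-n^+_{uv}$ equals $1$ on the event $B^\ell_{uv}$ that $C_u\ne C_v$ and $|C_u|,|C_v|\ge\ell$. It can be negative, and then equals $-1$, only if $|C_u|$ or $|C_v|$ lies in $[\ell/2,\ell)$. Hence
\[
\sum_{uv}q_{uv}\PP(B^\ell_{uv})\le2\alpha_\ell|E|+\sum_v\deg v\ \PP\bigl(\ell/2\le|C_v|<\ell\bigr).
\]
We average this over $\ell=2^{J+1},\dots,2^{2J}$. The corresponding intervals are disjoint, and $B^\ell_{uv}$ decreases in $\ell$. Therefore
\begin{equation}\label{twoarm}
\sum_{uv}q_{uv}\PP(B^{\ell}_{uv})\le2\bigl(\alpha_{2^J}+1/J\bigr)|E|\qquad\text{for all }\ell\ge4^J.
\end{equation}

We now average over $s$. If $uv$ is an $(\ell,\delta)$-interface, then reflecting $C_u$ yields a configuration in $B^\ell_{uv}$ with $q_{uv}\ge1-e^{-2\beta\delta}$. By Lemma~\ref{flip}, the expected number of interfaces is thus at most $(1-e^{-2\beta\delta})^{-1}$ times the right side of \eqref{twoarm}.
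\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The trees $T^{(n)}$ are tight by local convergence, and the measures lie in a compact space. Let $(T,\mu)$ be a limit along a subsequence. Up to labelling, $T$ is the given Galton--Watson tree. If $B_{R+1}(o_n)$ is a tree, then $\mu^{(n)}$ satisfies the Gibbs property in $T^{(n)}_R$. The Gibbs kernels are continuous, so $\mu$ is a.s.\ a Gibbs measure on $T$. It is also $O(N)$-invariant.

Next we show that $\mu$ is a.s.\ coherent. Fix $e\in\Sn$, $\delta>0$ and integers $r,\ell,j\ge2$. If all vertices of $T_r$ have degree at most $j$ in $T$, let $\Psi(T,\mu)$ be the probability that some edge of $T_r$ is an $(\ell,\delta)$-interface. Otherwise put $\Psi(T,\mu):=0$. This functional depends only on a ball of fixed radius, and it is lower semicontinuous. A given edge of $G_n$ lies in at most $j^{r+1}$ balls $B_r(v)$ in which all degrees are at most $j$. So Lemma~\ref{interface} gives
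\[
\E\,\Psi(T,\mu)\le j^{r+1}\eta_\ell\,\sup_n|E_n|/|V_n|.
\]
Let $\ell\to\infty$, and then $\delta\to0$ and $j,r\to\infty$. By Fubini's theorem, a.s.\ the following holds for almost every $e$:
\begin{equation}\label{noedge}
\text{$\mu$-a.s., no edge of $T$ joins two infinite $e$-clusters of opposite signs.}
\end{equation}

Suppose that \eqref{noedge} holds and $\mu(A_e\cap A_{-e})>0$. Then there are $R$ and $u,v\in L_{R+1}$ such that, with positive probability, $s_u\cdot e>0>s_v\cdot e$ and there are infinite open paths from $u$ in $T^u$ and from $v$ in $T^v$. This event involves neither the spins in $T_R$ nor the edges meeting $T_R$. Conditionally on it, with positive probability all spins of $T_R$ lie in $\Sn(e)$, and all edges of $T_R$ are open, as well as the edge from $u$ to its parent. The edge from $v$ to its parent then violates \eqref{noedge}. Thus $\mu$ is coherent.

By Fubini's theorem again, almost every extremal component $\nu$ of $\mu$ is coherent. By Lemma~\ref{gw} below and Theorem~\ref{thm:tree}, each such $\nu$ equals $\nu^p_T$ for some $p$, so its average over $O(N)$ is $\bar\nu_T$. Since $\mu$ is $O(N)$-invariant, we conclude that $\mu=\bar\nu_T$. The last two assertions follow from the same two results.
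\end{proof}

\section{The regular case and further remarks}\label{sec:regular}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
(i) We apply Theorem~\ref{thm:main} with $b=d-1$. The limit is deterministic, and it is invariant under the automorphisms of $T$ by Corollary~\ref{plus}. So the marginals converge weakly in probability, however $B_r(o_n)$ is identified with $T_r$. The logarithms of their densities are $\beta d$-Lipschitz in each spin. By the Arzel\`a--Ascoli theorem, the convergence holds in total variation.

(ii) The proof of Theorem~\ref{thm:main} shows that $\nu_T^p$ is extremal for some $p$, and hence for all $p$. By tail triviality and invariance under automorphisms, the covariance of $s_u$ and $s_v$ under $\nu^p_T$ tends to zero as the distance between $u$ and $v$ grows. Let $P$ denote the transition operator of the lazy simple random walk. On $T$, the distance between two independent walks tends to infinity in probability. Therefore
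\begin{equation}\label{lln}
(P^\ell s)(o)\to m(T)\,p\qquad\text{in }L^2(\nu^p_T)\text{ as }\ell\to\infty.
\end{equation}
On $G_n$, the spectral gap provides $\gamma>0$ such that
\begin{equation}\label{gap}
\frac1{|V_n|}\sum_{v\in V_n}\bigl|(P^\ell s)(v)-M_n\bigr|^2\le(1-\gamma)^{2\ell}\qquad\text{for all }n,\ \ell,\ s.
\end{equation}
For fixed $\ell$, part (i) shows that $((P^\ell s)(o_n),s|_{B_r(o_n)})$ converges in distribution to the corresponding pair under $\bar\nu_T$. The claim follows by letting $\ell\to\infty$ and using \eqref{lln} and \eqref{gap}.
\end{proof}

\begin{remark}
(i) The Galton--Watson structure enters only through Lemma~\ref{gw}. The conclusion $\mu=\bar\nu_T$ therefore holds whenever $|E_n|=O(|V_n|)$ and the limit tree a.s.\ satisfies (T1) or (T2). We do not prove it for arbitrary unimodular trees.\\
(ii) Lemma~\ref{interface} is valid on all finite graphs. The tree structure is essential in Lemma~\ref{messages}, and in Lemma~\ref{griffiths}, where it makes the integral over the transverse components factorize.\\
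(iii) Theorem~\ref{thm:tree} makes no statement about Gibbs measures which are not coherent. In particular, we do not claim uniqueness of the Gibbs measure under (T1).
\end{remark}

\section{Appendix}

It remains to verify the hypotheses of Theorem~\ref{thm:tree} for the trees of Theorem~\ref{thm:main}.

\begin{lemma}\label{gw}
Let $T$ be a Galton--Watson tree as in Theorem~\ref{thm:main}. If $b\rho\le1$, then (T1) holds a.s. If $b\rho>1$, then a.s.\ either $T$ is finite, so that (T1) holds, or (T2) holds.
\end{lemma}

\begin{proof}
We may assume $b>0$. Given the degree of the root, $b^{-R}|L_R|$, $R\ge1$, is a nonnegative martingale and thus a.s.\ bounded. This proves the first claim.

Now let $b\rho>1$, and fix $\lambda\in(1/b,\rho)$. Let $\xi$ be the number of children of a vertex $u\ne o$, and let $q<1$ be the probability that $T^u$ is finite. By a theorem of Lyons \cite{lyons}, a Galton--Watson tree of mean $b>1/\lambda$ with conductances $\lambda^j$ at depth $j$ is a.s.\ transient on the event of nonextinction. Hence $\PP(\theta_u>0)=1-q$. If $\theta_u>0$, then some vertex of $T^u$ has two children with $\theta>0$, since otherwise \eqref{theta} would give $\theta_u\le\lambda^j$ for all $j$. So the probability $q_k$ that $u$ is not $k$-rich decreases to $q$ as $k\to\infty$. For a supercritical process we have $\E[\xi q^{\xi-1};\xi\ge1]<1$. As $b<\infty$, we can thus choose $k$ with
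\[
\gamma:=\E[\xi;\ \xi>k]+\E[\xi q_k^{\xi-1};\ \xi\ge1]<1.
\]
Consider descending paths $u=v_0,\dots,v_j$ such that none of $v_0,\dots,v_{j-1}$ is $k$-good. Each of these vertices either has more than $k$ children, or has no $k$-rich child off the path. Since the subtrees off the path are independent, the expected number of such paths is at most $\gamma^j$. Hence a.s.\ every infinite descending path, from any starting vertex, contains a $k$-good vertex. This gives (T2) when $T$ is infinite.
\end{proof}

\end{document}
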